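# Kähler quotients and property (T) for three-dimensional Poincaré duality groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which 3-manifold groups and which three-dimensional Poincaré duality groups are quotients of a Kähler group by a normal subgroup with finite first Betti number. This sharpens and extends a theorem of Biswas, Mj and Seshadri, and answers their question about the Heisenberg group. The main step is to show that every non-amenable orientable $PD_3$-group has a unitary representation with stable spectral gap and non-zero first cohomology. In particular, no $PD_3$-group has property (T), and none is Kähler. Rudd had proved these two statements for residually finite groups.

## 1. Introduction

A *Kähler group* is the fundamental group of a compact Kähler manifold. A *$PD_n$-group* is an $n$-dimensional Poincaré duality group over $\mathbb Z$; we do not assume finite presentability. Write $b_1(N)=\dim H_1(N;\mathbb Q)$, and let $\Pi_g$ be the fundamental group of the closed orientable surface of genus $g$.

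### Previous results

Dimca and Suciu [DS] proved that an infinite closed 3-manifold group is not Kähler. Kotschick [K2] showed that the only infinite Kähler groups among all 3-manifold groups are the $\Pi_g$.

Biswas, Mj and Seshadri [BMS, Theorem 1.2] considered exact sequences
$$1\to N\to G\to Q\to 1$$
with $G$ Kähler, $N$ finitely generated, and $Q$ an infinite closed 3-manifold group that is not virtually cyclic. They showed that $Q$ is virtually either $\Pi_g\times\mathbb Z$ with $g\ge1$, or a lattice in the three-dimensional Heisenberg group. They asked whether the Heisenberg case occurs [BMS, Question 4.4].

Less is known for $PD_3$-groups, since Wall's question whether they are all 3-manifold groups is, to our knowledge, open. A Kähler $PD_3$-group must have $b_1=0$ (Kotschick [K1]) and property (T) (Delzant, see [BMS, Theorem 4.3]). Rudd [Ru] proved that *residually finite* $PD_3$-groups do not have property (T), and hence are not Kähler. This extended Fujiwara's theorem [F] for closed aspherical 3-manifolds. A proof of Cannon's conjecture, which covers hyperbolic $PD_3$-groups, has recently been announced [O]. We do not use it.

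### New results

Call a group $Q$ a **Kähler quotient** if $Q\cong G/N$ with $G$ Kähler and $b_1(N)<\infty$. Some condition on $N$ is necessary, because every finitely generated group is a quotient of some $\Pi_g$.

**Theorem A.** *Let $Q$ have a finite-index subgroup that is a $PD_3$-group or the fundamental group of a 3-manifold (not necessarily closed, compact or orientable). The following are equivalent.*

1. *$Q$ is a Kähler quotient.*
2. *$Q\cong G/N$, where $G$ is the fundamental group of a smooth complex projective variety and $N$ is free abelian of rank at most $3$.*
3. *One of the following holds:*
   - *(a) $Q$ is virtually $\mathbb Z^k$ with $0\le k\le3$;*
   - *(b) $Q$ is virtually $\Pi_g\times\mathbb Z^k$ with $g\geq2$ and $k\in\{0,1\}$, and $Q$ maps onto a cocompact lattice of $\mathrm{PSL}_2(\mathbb R)$ with virtually cyclic (possibly finite) kernel.*

Compared with [BMS], the theorem covers all $PD_3$-groups and all 3-manifolds, allows infinitely generated $N$, and gives a necessary and sufficient condition. It excludes the Heisenberg group, so [BMS, Question 4.4] has a negative answer. It also excludes $\mathbb H^2\times\mathbb R$-manifolds with non-orientable base orbifold.

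A unitary representation $\pi$ has *stable spectral gap* if $\pi\otimes\sigma$ has no almost invariant vectors for any unitary representation $\sigma$. Such a $\pi$ has no non-zero finite-dimensional subrepresentation, and its first cohomology $H^1$ equals the reduced cohomology $\overline H^1$.

**Theorem B.** *Every non-amenable orientable $PD_3$-group $Q$ has a unitary representation $\pi$ with stable spectral gap and $H^1(Q;\pi)\ne0$.*

**Corollary C.** *No $PD_3$-group has property (T). No $PD_3$-group is Kähler.*

*Proof.* Both properties pass to finite-index subgroups. Infinite amenable groups do not have (T), so the first claim follows from Theorem B. By Theorem A, a Kähler $PD_3$-group would be virtually $\mathbb Z^3$ or $\Pi_g\times\mathbb Z$. These groups have odd first Betti number, so they are not Kähler. ∎

Sections 2 and 3 prove Theorem B and use no 3-manifold theory. Sections 4 and 5 prove Theorem A.

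## 2. Second homology with $L^p$ coefficients

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. A **limit module** for $Q$ is a Banach ultraproduct
$$V=\prod\nolimits_{\mathcal U}\ell^{p_n}(Q;\mathbb R),\qquad p_n\in[1,2],$$
with $Q$ acting by left translation.

**Theorem 2.1.** *Let $Q$ be a non-amenable group of type $FP_3$. Then $H^1(Q;\ell^2Q)\neq0$, or $H_2(Q;V)\ne0$ for some limit module $V$.*

Step 1 below adapts the ultrapower method of Bader and Sauer [BS]. Step 2 is a real-coefficient form of Gersten's hyperbolicity criterion [G], which we prove to avoid assuming finite presentability. The passage from expansion to hyperbolicity also appears in [KN] and [Ru], where finite covers are used. We replace finite covers by a variation of the exponent, in the spirit of Shneiberg's stability theorem in interpolation theory.

*Proof.* Assume that $H_2(Q;V)=0$ for every limit module. We show that $H^1(Q;\ell^2Q)\ne0$.

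Choose a finite generating set $S$ and an exact sequence
$$F_3\to F_2\to F_1\to F_0\to\mathbb Z\to0$$
with each $F_i$ a finitely generated free $\mathbb ZQ$-module. We take $F_1\to F_0$ to be the chain complex of the Cayley graph. We take the basis elements of $F_2$ to map to edge loops, of length at most $L$.

The $Q$-translates of the basis of $F_i$ form a $\mathbb Z$-basis. Let $C_i^p$ be the real $\ell^p$-space on it. Write $\partial$ for the boundary matrices and $d$ for their transposes. Their absolute row and column sums are bounded, so they act on the spaces $C_i^p$ with norms bounded independently of $p$. In degrees at most $2$, the operators $\partial$ and $d$ compute $H_*(Q;\ell^pQ)$ and $H^*(Q;\ell^pQ)$ respectively.

Each $C^p_i$ is a finite sum of copies of $\ell^pQ$, and $\partial$ is a fixed matrix over $\mathbb ZQ$. Hence the ultraproduct of the complexes $C_*^{p_n}$ computes $H_2(Q;V)$.

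**Step 1. There is $C>0$ such that**
$$\operatorname{dist}_p(c,\ker\partial)\le C\|\partial c\|_p\qquad\text{for all }p\in[1,2],\ c\in C_2^p.\tag{1}$$

Otherwise there are $p_n\in[1,2]$ and $c_n\in C_2^{p_n}$ with
$$\operatorname{dist}(c_n,\ker\partial)=1,\qquad \|c_n\|\le2,\qquad\|\partial c_n\|\to0.$$
Then $(c_n)$ is a 2-cycle with coefficients in a limit module, so it is a boundary. Thus there are $b_n\in C_3^{p_n}$ with $\lim_{\mathcal U}\|c_n-\partial b_n\|=0$. This is impossible, since $\partial b_n\in\ker\partial$.

**Step 2. $Q$ is word hyperbolic.**

Write $|xy|$ for distance in the Cayley graph. Take a geodesic triangle with corners $x,y,z\in Q$. Let $\delta$ be the largest distance from a graph vertex on one side to the union of the other two sides. We bound $\delta$ independently of the triangle.

Assume that $\delta\ge1$ is attained at $m\in[x,y]$. The open ball $B$ of radius $\delta$ about $m$ misses $P=[x,z]\cup[z,y]$. Let $m_-\in[x,m]$ and $m_+\in[m,y]$ be the points at distance $\delta$ from $m$.

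*Claim: $m_-$ and $m_+$ are joined outside $B$ by a path of length at most $22\delta$.*

If $|xm|<2\delta$, walk from $m_-$ to $x$. Otherwise walk a distance $\delta$ from $m_-$ towards $x$, and then take a shortest path to $P$. Either way we reach a point $x'\in P$ by a path outside $B$ of length at most $2\delta$. In particular $|mx'|\le3\delta$. Define $y'$ in the same way from $m_+$. If $x'$ and $y'$ lie on a common side of $P$, join them along it, adding length at most $6\delta$.

Otherwise one of them lies on $[x,z]$ and the other on $[y,z]$. If $x'\in[x,z]$, walk from $x'$ along this side towards $z$. If $y'\in[x,z]$, walk from $y'$ towards $x$. Stop after distance $5\delta$ or on reaching the corner, at a point $w$. Let $w'$ be a nearest point to $w$ on $[x,y]\cup[y,z]$. Either $w$ is a corner and $w'=w$, or $|wm|\ge2\delta$ and $|ww'|\le\delta$. So $[w,w']$ misses $B$, and $|w'm|\le9\delta$. There are three cases.

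- If $w'\in[y,z]$, continue along this side to the other of $x',y'$. This adds length at most $12\delta$.
- If $w'\notin[y,z]$ and we started from $x'$, then $|xw'|\ge|xx'|+4\delta\ge|xm|+\delta$. So $w'\in[m_+,y]$, and we continue to $m_+$.
- If $w'\notin[y,z]$ and we started from $y'$, then $w'=x$ or $|xw'|\le|xy'|-4\delta\le|xm|-\delta$. So $w'\in[x,m_-]$, and we continue to $m_-$.

In each case the total length is at most $22\delta$, which proves the claim.

Together with the segment from $m_-$ to $m_+$, this path gives a cycle $\zeta=\partial c$ with $c\in F_2$ and $\|\zeta\|_1\le24\delta$. Consider the 1-Lipschitz functions $u(g)=\max(\delta-|mg|,0)$ and $v(g)=|xg|$. For an edge $e$ from $e_-$ to $e_+$, put
$$a(e)=\tfrac12\big(u(e_-)+u(e_+)\big)\big(v(e_+)-v(e_-)\big).$$
Only $[m_-,m_+]$ contributes to $\langle a,\zeta\rangle$, and so $\langle a,\zeta\rangle=\delta^2$. The sum of $a$ around a loop does not change if a constant is subtracted from $u$. Hence $\|da\|_\infty\le L^2$. Since $da$ annihilates $\ker\partial\subset C_2^1$, inequality (1) with $p=1$ gives
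$$\delta^2=\langle da,c\rangle\le L^2C\|\zeta\|_1\le24CL^2\delta .$$
Thus $\delta\le24CL^2$, and $Q$ is hyperbolic.

Being non-amenable, $Q$ is non-elementary. A non-elementary hyperbolic group has $H^1(Q;\ell^qQ)\ne0$ for all sufficiently large finite $q$ ([BP]; see also [T, Theorem 9.2]). Fix such an exponent $q_1>2$.

**Step 3. A uniform dichotomy.**

Define $T:C_1^q\to C_0^q\oplus C_2^q$ by $Ta=(\partial a,da)$. We show that there is $C'$ such that, for all $q\in[2,q_1]$:

- (i) if $H^1(Q;\ell^qQ)\ne0$, then $T$ has non-zero kernel on $C_1^q$;
- (ii) if $H^1(Q;\ell^qQ)=0$, then $\|a\|_q\le C'\|Ta\|_q$ for all $a\in C_1^q$.

On $C_0^q$ we have $\Delta:=\partial d=2|S|(1-R)$, where $R$ is the simple random walk operator. By Kesten's theorem its $\ell^2$-norm $\lambda$ is less than $1$. Interpolation with $\ell^\infty$ bounds its $\ell^q$-norm by $\lambda^{2/q}$. Thus $\Delta^{-1}$ is bounded on $C_0^q$, uniformly for $q\in[2,q_1]$.

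If $a$ is a cocycle that is not a coboundary, then $a-d\Delta^{-1}\partial a$ is a non-zero element of $\ker T$. This proves (i).

For (ii), let $p\in(1,2]$ be conjugate to $q$, and let $a\in C_1^q$. By (1),
$$|\langle a,\partial c\rangle|=|\langle da,c\rangle|\le C\|da\|_q\|\partial c\|_p\qquad(c\in C_2^p).$$
By Hahn–Banach there is $a'\in C_1^q$ with $da'=da$ and $\|a'\|_q\le C\|da\|_q$. By hypothesis $a-a'=df$ for some $f\in C_0^q$. Applying $\partial$ determines $f$, and we obtain
$$a=a'+d\Delta^{-1}(\partial a-\partial a').$$
This gives (ii), with $C'$ independent of $q$.

**Step 4. Lowering the exponent.**

Suppose $2\le r\le q\le q_1$ and $H^1(Q;\ell^qQ)\ne0$. Choose $a$ with $\|a\|_q=1$ and $Ta=0$. Put $\theta=q/r$ and $\phi(t)=\operatorname{sign}(t)|t|^\theta$. Applying $\phi$ coordinatewise gives $\|\phi(a)\|_r=1$.

For $|t|\le1$ we have $|\phi(t)-t|\le\theta-1\le q-r$. By homogeneity, a linear relation $\sum\lambda_it_i=0$ therefore implies
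$$\Big|\sum\lambda_i\phi(t_i)\Big|\le(q-r)\Big(\sum|\lambda_i|\Big)\max_i|t_i|^\theta .$$
Apply this to the non-zero entries of each row of $T$, take $r$-th powers, and sum over the rows. Each edge occurs in boundedly many rows, so
$$\|T\phi(a)\|_r\le C''(q-r),$$
with $C''>0$ depending only on the matrix $T$. If $q-r<1/(C'C'')$, then (ii) forces $H^1(Q;\ell^rQ)\neq0$.

The permitted step size does not depend on $q$. Starting from $q_1$, we reach $H^1(Q;\ell^2Q)\ne0$ in finitely many steps. ∎

## 3. Proof of Theorem B

The next construction is a variant of the Maharam extension argument of Marrakchi and de la Salle [MS]. What we need from it is that it retains a spectral gap.

**Proposition 3.1.** *Let $Q$ be finitely generated and non-amenable, and suppose $H^1(Q;V)\ne0$ for a limit module $V$. Then $H^1(Q;\pi)\ne0$ for some unitary representation $\pi$ with stable spectral gap.*

*Proof.* Let $S$ be a finite generating set. By Reiter's criterion there is $\kappa>0$ such that $\max_{s\in S}\|sh-h\|_1\ge4\kappa$ for every probability vector $h\in\ell^1Q$. For unit vectors $f,f'\in\ell^pQ$ with $1\le p\le2$, Hölder's inequality gives $\||f|^p-|f'|^p\|_1\le4\|f-f'\|_p$. Therefore
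$$\max_{s\in S}\|sf-f\|\ge\kappa\|f\|\tag{2}$$
holds in all these $\ell^pQ$, and hence in $V$.

Let $p=\lim_{\mathcal U}p_n$. The space $V$ is a Banach lattice on which $Q$ acts by lattice isometries. Disjoint elements $f,f'$ have disjointly supported representatives, so $\|f+f'\|^p=\|f\|^p+\|f'\|^p$. By Kakutani's theorem [LT, Theorem 1.b.2], $V$ and its closed sublattices are $L^p$-spaces.

Let $b:Q\to V$ be a cocycle that is not a coboundary. An affine isometric action on $L^p$ with a bounded orbit has a fixed point, by uniform convexity for $p>1$ and by [BGM] for $p=1$. So $b$ is unbounded.

The closed sublattice generated by $b(Q)$ is separable and $Q$-invariant. Identify it with $L^p(\Omega,\mu)$ for a standard probability space. By the Banach–Lamperti description of lattice isometries, the action comes from a non-singular action on $\Omega$:
$$(gf)(x)=J_g(x)^{1/p}f(g^{-1}x),\qquad J_g=\frac{d(g_*\mu)}{d\mu}.$$

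If $p=2$, let $\pi$ be the complexification of this representation, and put $h_F(x)=|F(x)|^2$.

If $p<2$, put $\mathcal H=L^2\big(\Omega\times(0,\infty),\ \mu\otimes t^{-1-p}dt\big)$ and define
$$(\pi(g)F)(x,t)=e^{it\,b(g)(x)}F\big(g^{-1}x,\ J_g(x)^{1/p}t\big),\qquad h_F(x)=\int_0^\infty|F(x,t)|^2\frac{dt}{t^{1+p}}.$$
The cocycle identities for $b$ and $J$ show that $\pi$ is an action on measurable functions. A change of variable in $t$ gives
$$h_{\pi(g)F}(x)=J_g(x)\,h_F(g^{-1}x),\tag{3}$$
so $\pi$ is unitary on $\mathcal H$. The formula $\beta(g)=\pi(g)1-1=e^{it\,b(g)}-1$ defines a cocycle, and
$$\|\beta(g)\|_{\mathcal H}^2=\|b(g)\|_p^p\int_0^\infty|e^{it}-1|^2\frac{dt}{t^{1+p}}.$$
The integral is finite and positive. So $\beta$ takes values in $\mathcal H$ and is unbounded.

In both cases $H^1(Q;\pi)\neq0$ and (3) holds. Let $\sigma$ be any unitary representation. View a unit vector $F$ of $\pi\otimes\sigma$ as a function with values in the space of $\sigma$, and define $h_F$ by the same formula. Then (3) still holds. So $f=h_F^{1/p}$ is a unit vector of $L^p(\Omega)$ with $gf=h_{gF}^{1/p}$. By (2) and Cauchy–Schwarz,
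$$\kappa^p\le\max_{s}\|sf-f\|_p^p\le\max_s\|h_{sF}-h_F\|_1\le2\max_s\|sF-F\|.$$
Thus $\pi$ has stable spectral gap. ∎

*Proof of Theorem B.* The regular representation of a non-amenable group has stable spectral gap, so we are done if $H^1(Q;\ell^2Q)\ne0$. Otherwise Theorem 2.1 gives a limit module with $H_2(Q;V)\ne0$. Poincaré duality gives $H^1(Q;V)\cong H_2(Q;V)$, and Proposition 3.1 applies. ∎

## 4. Restrictions on Kähler quotients

In this section $X$ is a compact Kähler manifold, $G=\pi_1X$, and $\rho:G\to Q$ is a surjection whose kernel $N$ has $b_1(N)<\infty$.

Finite-index subgroups of $Q$ are again Kähler quotients, with the same $N$. So are quotients of $Q$ by finitely generated normal subgroups $K$, because $b_1(\rho^{-1}K)\le b_1(N)+b_1(K)$.

The first lemma is a relative version of an argument of Reznikov [Re] and Delzant [BMS, Theorem 4.3].

**Lemma 4.1.** *Suppose $Q$ has a unitary representation $(\pi,\mathcal H)$ with no non-zero finite-dimensional subrepresentation and with $\overline H^1(Q;\pi)\ne0$. Then the map $H^2(Q;\mathbb R)\to H^2(X;\mathbb R)$ is non-zero.*

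*Proof.* We first show that every cocycle $c:G\to\mathcal H$ descends to $Q$. Its restriction to $N$ is a homomorphism satisfying $c(gng^{-1})=\pi(\rho g)c(n)$. So the span of $c(N)$ is an invariant subspace of dimension at most $b_1(N)$. It is therefore zero.

Let $E\to X$ be the flat Hilbert bundle of $\pi\circ\rho$. We recall why it has a non-zero harmonic 1-form. Take a cocycle with non-zero reduced class, so that the associated affine action has no almost fixed points. Choose a smooth equivariant map $\Phi:\widetilde X\to\mathcal H$. Let $\alpha$ be the $L^2$-projection of $d\Phi$ onto the orthogonal complement of $dC^\infty(X,E)$. Then $\alpha$ is weakly closed and coclosed, so it is smooth and harmonic by elliptic regularity. If $\alpha$ were zero, there would be equivariant maps of arbitrarily small energy. The Poincaré inequality on a large bounded connected domain of $\widetilde X$ would then give almost fixed points. So $\alpha\ne0$.

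The Kähler identities are local and hold for $E$. Hence the $(1,0)$- and $(0,1)$-parts of $\alpha$ are harmonic, and thus closed. Let $\eta$ be a non-zero one. The Hermitian product gives a closed scalar 2-form $\langle\eta\wedge\eta\rangle$. If $\omega$ is the Kähler form and $n=\dim_{\mathbb C}X$, then
$$\int_X\langle\eta\wedge\eta\rangle\wedge\omega^{n-1}$$
is a non-zero multiple of $\|\eta\|^2_{L^2}$. So this form has non-zero class in $H^2(X;\mathbb C)$.

Let $c$ be the period cocycle of $\eta$. By the first paragraph it is a cocycle on $Q$. By compatibility of cup and wedge products, the class of $\langle\eta\wedge\eta\rangle$ is, up to sign, the pullback of the class of the 2-cocycle $(g,h)\mapsto\langle c(g),\pi(g)c(h)\rangle$ on $Q$. Taking real or imaginary parts finishes the proof. ∎

**Lemma 4.2.** *If $Q$ is $\mathbb Z^2$ or a cocompact lattice in $\operatorname{Isom}(\mathbb H^2)$, then $H^2(Q;\mathbb R)\to H^2(X;\mathbb R)$ is non-zero. In the second case $Q$ preserves orientation.*

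*Proof.* A cocompact lattice in $\operatorname{Isom}(\mathbb H^2)$ has positive first $\ell^2$-Betti number, so Lemma 4.1 applies to its regular representation. By transfer, $H^2(Q;\mathbb R)\neq0$ forces $Q$ to preserve orientation.

Let $Q=\mathbb Z^2$. The two coordinates pull back to independent classes $[\alpha+\bar\alpha]$ and $[\beta+\bar\beta]$, with $\alpha,\beta$ holomorphic 1-forms. Suppose their cup product vanishes. If $\beta=\lambda\alpha$, then $\lambda\notin\mathbb R$ and the product is $(\bar\lambda-\lambda)[\alpha\wedge\bar\alpha]\ne0$. So $\alpha$ and $\beta$ are linearly independent, and the $(2,0)$-part of the product gives $\alpha\wedge\beta=0$.

By the Castelnuovo–de Franchis theorem [ABCKT, Chapter 2], both forms are pulled back by a holomorphic map with connected fibres onto a curve of genus $g\ge2$. Thus $\rho$ factors through a surjection $G\to\Pi_g$, and $N$ maps onto $\ker(\Pi_g\to\mathbb Z^2)$. That kernel is free of infinite rank, contradicting $b_1(N)<\infty$. ∎

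**Corollary 4.3.** *If a Kähler quotient $Q$ is a central extension of $\Pi_g$ by $\mathbb Z$, with $g\ge1$, then $Q\cong\Pi_g\times\mathbb Z$.*

*Proof.* The Euler class in $H^2(\Pi_g;\mathbb Z)=\mathbb Z$ pulls back to zero on $Q$, and hence on $X$. By Lemma 4.2, applied to $G\to\Pi_g$, it is zero. ∎

**Lemma 4.4.** *If $A\in\mathrm{SL}_2(\mathbb Z)$ has a real eigenvalue $\lambda_0>1$, then $Q=\mathbb Z^2\rtimes_A\mathbb Z$ is not a Kähler quotient.*

*Proof.* Suppose it is. Let $\chi:G\to\mathbb Z$ be the projection and $N'=\ker\chi$, so that $b_1(N')<\infty$. Let $\mathbb C_t$ be the module on which $g$ acts by $e^{t\chi(g)}$. For real $t\ne0$, inflation–restriction shows that $H^1(G;\mathbb C_t)\ne0$ exactly when $e^t$ is an eigenvalue of the generator of $\mathbb Z$ on $H_1(N';\mathbb C)$. This happens for only finitely many $t$, and it happens for $t=\log\lambda_0$.

On the other hand, represent $-\chi$ by $\alpha+\bar\alpha$ with $\alpha$ holomorphic. The local system $\mathbb C_t$ corresponds to the Higgs bundle $(\mathcal O_X,t\alpha)$. By [Si, Lemma 2.2], its cohomology is that of the complex of smooth forms with differential $\bar\partial+t\alpha\wedge$. For $t\ne0$, multiplying forms of type $(j,k)$ by $t^j$ identifies the complex for the parameter $1$ with the complex for $t$. So $\dim H^1(G;\mathbb C_t)$ is independent of $t\ne0$, a contradiction. ∎

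**Lemma 4.5.** *If a surjection $\chi:Q\to\mathbb Z$ has a kernel that is not finitely generated, then a finite-index subgroup of $Q$ maps onto some $\Pi_g$, $g\geq 2$, with finitely generated kernel.*

*Proof.* The kernel of $\chi\rho$ is not finitely generated. By the theorem of Napier and Ramachandran [NR] (see also [D, Corollaire 1.3]), $\chi\rho$ factors through the surjection $f:G\to\Gamma$ induced by a holomorphic fibration over a compact hyperbolic orbifold curve. Here $\Gamma$ is a cocompact lattice in $\mathrm{PSL}_2(\mathbb R)$. We use the orbifold structure given by the fibre multiplicities. Then $K=\ker f$ is the image of the fundamental group of a general fibre, so it is finitely generated [C].

Put $\Lambda=\Gamma/f(N)=Q/\rho(K)$. The character $\chi$ factors through $\Lambda$, so $\Lambda$ is infinite. It acts faithfully, properly, cocompactly and holomorphically on the Riemann surface $Y=\mathbb H^2/f(N)$. Hence $Y$ is non-compact and $\pi_1Y$ is free. Since $\pi_1Y$ is a quotient of $f(N)$, it has finite rank.

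The lifts of elements of $\Lambda$ form a cocompact discrete group $\widetilde\Lambda$ of automorphisms of the universal cover $\widetilde Y$, and $\widetilde\Lambda/\pi_1Y=\Lambda$.

If $\widetilde Y=\mathbb C$, then $\Lambda$ is finitely generated and virtually abelian. As $\rho(K)$ is finitely generated, so is $\ker\chi$, contrary to assumption.

So $\widetilde Y=\mathbb H^2$. A finitely generated normal subgroup of infinite index in a cocompact Fuchsian group is trivial. Therefore $\Lambda=\widetilde\Lambda$ is a cocompact Fuchsian group. Take the preimage in $Q$ of a torsion-free finite-index subgroup of $\Lambda$. ∎

## 5. Proof of Theorem A

We use the following published results.

- **(F1)** If $Q$ is a $PD_3$-group, $K$ is a finitely generated normal subgroup, and $Q/K$ is a $PD_r$-group with $r\in\{1,2\}$, then $K$ is a $PD_{3-r}$-group ([HK]; [Hi, Theorem 1.19]). A $PD_1$-group is infinite cyclic, and a $PD_2$-group is a closed surface group [EML].
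- **(F2)** A finitely generated 3-manifold group is the group of a compact 3-manifold (Scott). It has a finite-index subgroup that is $\mathbb Z^k$ with $k\le2$, or is $\mathbb Z^2\rtimes\mathbb Z$, or maps onto a free group of rank two. This follows from geometrization and work culminating in that of Wise and Agol [A]; see [AFW].
- **(F3)** Let $M$ be a compact orientable 3-manifold, and $K$ a non-trivial finitely generated normal subgroup of infinite index in $\pi_1M$. Then $K\cong\mathbb Z$ or $\pi_1M/K$ is virtually cyclic (Hempel–Jaco; [He, Theorem 11.1]).

**Proposition 5.1.** *A $PD_3$-group $Q$ that is a Kähler quotient is virtually the fundamental group of a closed 3-manifold.*

*Proof.* We pass freely to finite-index subgroups, so assume that $Q$ is orientable. We first arrange that $b_1(Q)>0$.

If $Q$ is non-amenable, Theorem B and Lemma 4.1 give $b_2(Q)>0$. By duality $b_1(Q)>0$.

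If $Q$ is amenable, it does not have property (T). By Shalom's theorem [Sh], it has an irreducible unitary representation $\pi$ with $\overline H^1(Q;\pi)\ne0$. If $\pi$ is infinite-dimensional, Lemma 4.1 and duality apply as before. Otherwise the associated affine action has infinite image, which is an amenable linear group. This image is virtually solvable by the Tits alternative. An infinite finitely generated virtually solvable group has a finite-index subgroup with $b_1>0$, and hence so does $Q$.

Now choose a surjection $\chi:Q\to\mathbb Z$. If $\ker\chi$ is finitely generated, it is a closed surface group by (F1). Every outer automorphism of a closed surface group is induced by a homeomorphism, so $Q$ is the group of a mapping torus. Otherwise Lemma 4.5 and (F1) show that $Q$ is virtually a central extension of some $\Pi_g$ by $\mathbb Z$. Such an extension is the group of a circle bundle. ∎

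### (1) implies (3)

By Proposition 5.1 and (F2), $Q$ is virtually the group of a compact orientable 3-manifold. We first determine $Q$ up to finite index, going through the cases of (F2). The case $\mathbb Z^k$ needs no argument.

Suppose $Q$ is virtually $\mathbb Z^2\rtimes_A\mathbb Z$. After replacing $A$ by a power, it lies in $\mathrm{SL}_2(\mathbb Z)$ and either is unipotent or has an eigenvalue greater than $1$. Lemma 4.4 excludes the latter. In the unipotent case the group is a central extension of $\mathbb Z^2$ by $\mathbb Z$, so it is $\mathbb Z^3$ by Corollary 4.3.

Suppose a finite-index subgroup maps onto a free group of rank two. Composing with a surjection to $\mathbb Z$ gives a character whose kernel is not finitely generated. By Lemma 4.5, a further finite-index subgroup maps onto $\Pi_g$, $g\ge2$, with finitely generated kernel. By (F3) this kernel is trivial or $\mathbb Z$. In the latter case it is central in a subgroup of index at most two, and Corollary 4.3 applies.

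So either (a) holds, or $Q$ contains $\Pi_g\times\mathbb Z^k$ with finite index, where $g\ge2$ and $k\le1$.

In the second case, let $Q_1$ be the normal core of this subgroup. Its centre $Z=Q_1\cap\mathbb Z^k$ is normal in $Q$, and $Q_1/Z$ is a closed hyperbolic surface group of finite index in $Q/Z$. By Nielsen realization [Ke], $Q/Z$ maps with finite kernel onto a cocompact lattice $\Gamma<\operatorname{Isom}(\mathbb H^2)$. The kernel of $Q\to\Gamma$ is virtually cyclic, so $\Gamma$ is a Kähler quotient. By Lemma 4.2, $\Gamma<\mathrm{PSL}_2(\mathbb R)$. This is (b).

### (3) implies (2)

In case (a), let $A\cong\mathbb Z^k$ be a normal subgroup of finite index, and let $D$ be a point.

In case (b), let $Q$ act on $D=\mathbb H^2$ through the given lattice, with kernel $K$. Then $K\cap(\Pi_g\times\mathbb Z^k)=\mathbb Z^k$. Indeed, $\Pi_g$ has no non-trivial virtually cyclic normal subgroup, and lattices in $\mathrm{PSL}_2(\mathbb R)$ have trivial centralizer. Choose a finite-index subgroup $A\le\mathbb Z^k$ that is characteristic in $K$, and hence normal in $Q$.

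In both cases $Q$ has a finite-index subgroup $\Pi\times A$, where $\Pi$ is trivial or a surface group and acts freely, properly and cocompactly on $D$.

The class of the extension $A\to Q\to Q/A$ vanishes on the finite-index subgroup $\Pi$ of $Q/A$. So it vanishes in $H^2(Q/A;A\otimes\mathbb Q)$. Hence there is a cocycle $\tau:Q\to A\otimes\mathbb Q$, for the conjugation action, that restricts to the inclusion on $A$.

The restriction $\tau|_\Pi$ is a homomorphism. Pass to a finite-index subgroup of $\Pi$ so that $\tau(\Pi)\subset A$. Then replace $\Pi$ by $\{\gamma\,\tau(\gamma)^{-1}:\gamma\in\Pi\}$, so that $\tau(\Pi)=0$.

Let $G=A\rtimes Q$ act holomorphically on $D\times(A\otimes\mathbb C)$ by
$$(a,g)\cdot(y,z)=\big(gy,\ g\cdot z+\tau(g)+ia\big).$$
The finite-index subgroup $A\times(\Pi\times A)$ acts freely and properly. Its quotient is the projective manifold $(D/\Pi)\times(\mathbb C/\mathbb Z[i])^k$. Let $G_0$ be the normal core of this subgroup.

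By Serre's construction [ABCKT, Chapter 1], the finite group $G/G_0$ acts freely on a simply connected projective manifold $W$. The diagonal action of $G$ on $D\times(A\otimes\mathbb C)\times W$ is then free and proper. The quotient is a free quotient of a projective manifold by the finite group $G/G_0$, so it is projective. Its fundamental group is $G$, and the kernel of $G\to Q$ is $A\cong\mathbb Z^k$.

Finally, (2) trivially implies (1). ∎
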